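\documentclass[12pt,a4paper]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=2cm]{geometry}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Corollary}{Corollary}[section]
\newtheorem{Claim}{Claim}[section]
\newtheorem{Definition}{Definition}[section]
\numberwithin{equation}{section}

\newcommand{\gaussm}[2]{\genfrac{[}{]}{0pt}{}{#1}{#2}_{q}}
\newcommand{\pg}{\operatorname{PG}}
\newcommand{\gl}{\operatorname{GL}}
\newcommand{\f}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\Q}{\mathcal{Q}}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\begin{document}

\title{The chromatic index for subspaces of finite projective spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
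Let $\chi'_d(\pg(n,q))$ be the least number of colors needed to color the $d$-subspaces of $\pg(n,q)$ so that intersecting subspaces receive different colors. If there are $N$ such subspaces and at most $\mu$ of them can be pairwise disjoint, then $\chi'_d(\pg(n,q))\geq\lceil N/\mu\rceil$. We prove that equality holds for every prime power $q$, every $d\geq 1$ and all sufficiently large $n$, with no divisibility condition on $n$. This is the projective analogue of Baranyai's formula for the chromatic index of complete uniform hypergraphs. It is derived from a necessary and sufficient condition for the $d$-subspaces to be partitioned into partial spreads with prescribed small sets of holes.
\end{abstract}

\section{Introduction}

The {\em chromatic index} of a hypergraph is the least number of matchings into which its edges can be partitioned. It is at least the number of edges divided by the size of a largest matching. Baranyai \cite{bar} proved that this bound, rounded up, is exact for complete uniform hypergraphs: the $k$-subsets of a $v$-set can be partitioned into $\lceil\binom{v}{k}/\lfloor v/k\rfloor\rceil$ matchings. We study the corresponding problem for subspaces.

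Let $q$ be a prime power and let $V$ be an $(n+1)$-dimensional vector space over $\f_q$. The {\em $d$-subspaces} of $\pg(n,q)$ are the $(d+1)$-dimensional subspaces of $V$, which we regard as sets of projective points. Their number is the Gaussian coefficient $\gaussm{n+1}{d+1}$. A {\em partial $d$-spread} is a family of pairwise disjoint $d$-subspaces, and the points that it leaves uncovered are its {\em holes}. We write $\mu_d(n,q)$ for the largest size of a partial $d$-spread. A partial $d$-spread without holes is a {\em $d$-spread}, and there is one precisely when $d+1$ divides $n+1$. A {\em $d$-parallelism} is a partition of all $d$-subspaces into $d$-spreads. Let $\chi'_d(\pg(n,q))$ be the least number of partial $d$-spreads into which the $d$-subspaces can be partitioned. For $d=1$ this is the usual chromatic index of $\pg(n,q)$. Counting gives the following bound.

\begin{Lemma}\label{lem:lower}
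For $1\leq d\leq n$, we have $\chi'_d(\pg(n,q))\geq\left\lceil\gaussm{n+1}{d+1}\big/\mu_d(n,q)\right\rceil$.
\end{Lemma}

When $d+1$ divides $n+1$, equality means that a $d$-parallelism exists. Most of the earlier work concerns lines.

\begin{Theorem}\label{thm:known}
Equality holds in Lemma~\ref{lem:lower} for $d=1$ and $n\geq 3$ in the following cases:
\begin{enumerate}
\item[$(1)$] {\rm \cite{b74,d72}} $n+1$ is a power of $2$;
\item[$(2)$] {\rm \cite{b76,m13}} $q=2$;
\item[$(3)$] {\rm \cite{xf}} $n$ is odd and $q\in\{3,4,8,16\}$.
\end{enumerate}
\end{Theorem}

Xu and Feng \cite{xf} conjectured that equality always holds for lines. For $n>d\geq 2$, the only $d$-parallelisms that we know of in the literature are those of $\pg(5,2)$ \cite{sar}, and Etzion \cite[Research problem 90]{etz} asked for an infinite family. Families of pairwise disjoint $d$-spreads were constructed in \cite{etz15,zz}. For fixed $q$ and $d$, the theorem of Pippenger and Spencer \cite{ps} shows that Lemma~\ref{lem:lower} is sharp up to a factor $1+o(1)$. We show that it is exact.

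\begin{Theorem}\label{thm:main}
For any prime power $q$ and any integer $d\geq 1$, there is an integer $n_0(q,d)$ such that for every $n\geq n_0(q,d)$,
$$\chi'_d(\pg(n,q))=\left\lceil\gaussm{n+1}{d+1}\Big/\mu_d(n,q)\right\rceil.$$
\end{Theorem}

The proof does not require the value of $\mu_d(n,q)$. Let $r$ be the remainder of $n+1$ modulo $d+1$. For $r\geq 1$ and $n\geq 2d+1$, Beutelspacher \cite{b75} showed that
\begin{equation}\label{eq:beu}
\mu_d(n,q)\geq\frac{q^{n+1}-q^{d+1+r}}{q^{d+1}-1}+1,
\end{equation}
and N\u astase and Sissokho \cite{ns} proved equality when $\gaussm{r}{1}\leq d$. In all these cases Theorem~\ref{thm:main} is an explicit formula. Its two simplest instances are as follows, where the evaluation in (2) is carried out in \cite[Section 1]{xf}.

\begin{Corollary}\label{cor:main}
Let $q$ be any prime power.
\begin{enumerate}
\item[$(1)$] For $n\geq n_0(q,d)$, $\pg(n,q)$ has a $d$-parallelism if and only if $d+1$ divides $n+1$.
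\item[$(2)$] For even $n\geq n_0(q,1)$, we have $\chi'_1(\pg(n,q))=\gaussm{n}{1}+q+1$.
\end{enumerate}
\end{Corollary}

In Section~\ref{sec:2} we construct absorbers for colorings of subspaces. In Section~\ref{sec:3} we use them to find colorings in which the holes of every color class are prescribed (Theorem~\ref{thm:holes}), and then choose the holes so as to attain Lemma~\ref{lem:lower}.

The plan of reserving a random set, building an absorber for it and then applying the nibble follows Delcourt and Postle \cite{dp} and Keevash \cite{kee}. Local decoders and exchange gadgets are standard in that work. The use of a small generating set modulo an integer comes from the proof of the existence of subspace designs by Keevash, Sah and Sawhney \cite{kss} (see also \cite{kee}). We also use the regularity boosting of Glock, K\"uhn, Lo and Osthus \cite{gklo} and the robustly matchable graphs of Montgomery \cite{mon}. The main additions here are an almost linear right inverse of the incidence map, which lets us share a correction among many colors (Lemmas~\ref{lem:inverse} and~\ref{lem:signed}), and the exact distribution of the holes (Lemmas~\ref{lem:slack} and~\ref{lem:design}).

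\section{Absorbers in $\pg(n,q)$}\label{sec:2}

From now on $q$ and $d$ are fixed and $k=d+1$. We call the $d$-subspaces {\em blocks}, and write $\PP$ and $\B$ for the sets of points and blocks. Put
$$v=|\PP|,\qquad N=|\B|,\qquad \theta=\gaussm{k}{1},\qquad D=\gaussm{n}{k-1}.$$
A block has $\theta$ points, a point lies on $D$ blocks, and $N\theta=Dv$. Also $D=\Theta(v^{k-1})$, so $v=O(D)$, and two points lie on $O(D/v)$ common blocks.

Constants implied by $O(\cdot)$ and $\Theta(\cdot)$ depend only on $q$ and $d$. We write $\alpha\ll\beta$ to say that the positive constant $\alpha$ is sufficiently small in terms of $q$, $d$ and $\beta$. The dimension $n$ is always sufficiently large in terms of all constants. Terms $o(\cdot)$ refer to $n\to\infty$ and are uniform over points and colors. Whenever we apply the inequalities of Hoeffding and McDiarmid, the failure probability is smaller than any power of $1/v$ and the number of events is polynomial in $v$, so all the estimates hold simultaneously.

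Sets and multisets are identified with their characteristic vectors. For a vector $y$, let $|y|$ be the vector of absolute values and $\|y\|$ their sum. Inequalities and estimates for vectors are meant entrywise. Let $[T]\in\Z^{\B}$ be the unit vector of a block $T$. Define
$$\partial:\R^{\B}\to\R^{\PP},\qquad(\partial y)(p)=\sum_{T\ni p}y(T),\qquad\text{and}\qquad\Lambda=\partial(\Z^{\B}).$$
Thus $\partial[T]=T$, and $\Lambda$ consists of the integer combinations of blocks.

Let $U$ be a $(k+1)$-dimensional subspace of $V$ and let $p$ be a point of $U$. Put $M=q^{k-1}\theta$ and
$$\delta_{p,U}=q^{k-1}\sum_{p\in T\subset U}[T]-\gaussm{k-1}{1}\sum_{p\notin T\subset U}[T].$$
Any other point of $U$ lies on $\gaussm{k-1}{1}$ blocks of the first sum and on $q^{k-1}$ blocks of the second. Hence
\begin{equation}\label{eq:decoder}
\partial\delta_{p,U}=M\cdot\{p\}.
\end{equation}

\begin{Definition}
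A {\em grid} consists of the {\em rows} $\psi(a\otimes\f_q^k)$ and the {\em columns} $\psi(\f_q^k\otimes a)$, $a\neq 0$, given by an injective linear map $\psi:\f_q^k\otimes\f_q^k\to V$.
\end{Definition}

These are the two rulings of a Segre variety. The $\theta$ rows and the $\theta$ columns give two partitions of the same $\theta^2$ points into blocks, and each row meets each column in one point. We consider three {\em extension problems}:
\begin{enumerate}
\item[(i)] given a point, find a block through it;
\item[(ii)] given a block $T$, find a grid with row $T$;
\item[(iii)] given blocks $T,T'$ with exactly one common point, find a grid with row $T$ and column $T'$.
\end{enumerate}
Each can be solved by extending a basis. The given points are {\em old}, and the other points of an extension are {\em new}.

\begin{Lemma}\label{lem:ext}
For a uniformly random extension in any of these problems, the following hold.
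\begin{enumerate}
\item[$(1)$] A fixed point is a new point with probability $O(1/v)$.
\item[$(2)$] A fixed block, other than the given ones, belongs to the extension with probability $O(1/D)$ if it contains an old point, and with probability $O(1/N)$ otherwise.
\end{enumerate}
\end{Lemma}

\begin{proof}
Let $U$ be the span of the old points. No new point lies in $U$. This is clear in (i) and (ii). In (iii), if $T=\psi(a_0\otimes\f_q^k)$ and $T'=\psi(\f_q^k\otimes b_0)$, then $\psi(a\otimes b)\in U$ only if $a\otimes b$ vanishes in $(\f_q^k/\langle a_0\rangle)\otimes(\f_q^k/\langle b_0\rangle)$, that is, only if the point is old.

The pointwise stabilizer of $U$ in $\gl(V)$ permutes the extensions. It is transitive on the $v-O(1)$ points outside $U$, on the $(1-o(1))D$ blocks meeting $U$ exactly in a specified point, and on the $(1-o(1))N$ blocks disjoint from $U$. Since an extension has $O(1)$ points and blocks, both statements follow.
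\end{proof}

The next lemma gives an integral right inverse of $\partial$ that is linear up to a small error.

\begin{Lemma}\label{lem:inverse}
For every $\rho\in(0,1)$ there is a constant $\Delta$ for which one can find a map $\sigma:\Lambda\to\Z^{\B}$ with $\sigma(0)=0$, vectors $a_p\in\R^{\B}$ for $p\in\PP$, and a nonnegative vector $b\in\R^{\B}$ such that
\begin{enumerate}
\item[$(1)$] $\partial\sigma(z)=z$ and $|\sigma(z)-\sum_p z(p)a_p|\leq b$ for every $z\in\Lambda$;
\item[$(2)$] $\|a_p\|=O(1)$ for every $p$, and $\|b\|=O(\rho v)$;
\item[$(3)$] $\partial(b+\sum_p|a_p|)\leq\Delta$.
\end{enumerate}
\end{Lemma}

\begin{proof}
Put $\gamma=\rho^{\theta^2}/4$ and take an integer $\Delta_0$ with $1/\Delta_0\ll\gamma$.

\underline{First we choose a small set of points.} Let $K_0$ contain each point independently with probability $\rho$. In any extension problem, the proportion of extensions whose new points all lie in $K_0$ has mean at least $4\gamma$. By Lemma~\ref{lem:ext}, a single point affects this proportion by $O(1/v)$. By McDiarmid's inequality we can fix $K_0$ so that $|K_0|\leq2\rho v$ and all these proportions are at least $2\gamma$.

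We build a set $\mathcal S$ of blocks, starting from the empty set. Call a point saturated once it lies on $\Delta_0$ members of $\mathcal S$. As long as possible, add a block that lies in $K_0$, has no saturated point, and is not in the subgroup of $(\Z/M\Z)^{K_0}$ generated by $\mathcal S$. Each step at least doubles this subgroup. Hence at the end $|\mathcal S|\leq|K_0|\log_2M=O(\rho v)$, and $O(v/\Delta_0)$ points are saturated. Let $K$ be the set of unsaturated points of $K_0$. Every block inside $K$ is congruent modulo $M$ to an integer combination of members of $\mathcal S$.

Call an extension {\em good} if its new points lie in $K$. By Lemma~\ref{lem:ext}, a proportion at least $2\gamma-O(1/\Delta_0)\geq\gamma$ of the extensions in any problem are good. For each $p\notin K$ in turn, choose a good block $T_p$ through $p$ that avoids the points already lying on $\Delta_0$ of the chosen blocks. This is possible because there are only $O(v/\Delta_0)$ such points.

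\underline{Next we reduce every vector of $\Lambda$ to $K$.} Let $\Lambda_K$ be the lattice generated by the blocks inside $K$.

\begin{Claim}\label{claim:reduce}
Every block $T$ satisfies $T\equiv\sum_{p\in T\setminus K}T_p\pmod{\Lambda_K}$.
\end{Claim}

\begin{proof}
Suppose first that $T\setminus K=\{p\}$. By Lemma~\ref{lem:ext}, some good block $T'$ through $p$ meets $T\cup T_p$ only in $p$. In a good grid with row $T$ and column $T'$, all other rows and columns lie in $K$. The rows and the columns have the same sum, so $T\equiv T'$. In the same way $T_p\equiv T'$.

For general $T$, take a good grid with row $T$. The other rows lie in $K$, so $T$ is congruent to the sum of the columns. The column through $p\in T$ lies in $K$ if $p\in K$, and is congruent to $T_p$ otherwise.
\end{proof}

\underline{Finally we define $\sigma$.} For each point $x$ choose a $(k+1)$-dimensional subspace $U_x$ through $x$ so that every point lies in $O(1)$ of them. The images of one such pair under a Singer cycle will do. Write $\delta_x=\delta_{x,U_x}$.

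Let $z\in\Lambda$. By Claim~\ref{claim:reduce} and linearity, $z'=z-\sum_{p\notin K}z(p)T_p$ lies in $\Lambda_K$. So there is $y\in\{0,\ldots,M-1\}^{\mathcal S}$ with $z'\equiv\partial y\pmod M$. We take $y=0$ when $z=0$. Set
$$\sigma(z)=\sum_{p\notin K}z(p)[T_p]+y+\sum_{x\in\PP}\frac{(z'-\partial y)(x)}{M}\,\delta_x.$$
This vector is integral, and $\partial\sigma(z)=z$ by \eqref{eq:decoder}. Put
$$a_p=\frac{\delta_p}{M}\quad(p\in K),\qquad a_p=[T_p]-\sum_{x\in T_p\setminus\{p\}}\frac{\delta_x}{M}\quad(p\notin K),\qquad b=\sum_{T\in\mathcal S}\Big(M[T]+\sum_{x\in T}|\delta_x|\Big).$$
Then $\sigma(z)-\sum_pz(p)a_p=\sum_{T\in\mathcal S}y(T)([T]-\sum_{x\in T}\delta_x/M)$, which gives (1). Part (2) follows from $|\mathcal S|=O(\rho v)$. Each point lies on at most $\Delta_0$ members of $\mathcal S$, on at most $\Delta_0$ blocks $T_p$ and in $O(1)$ subspaces $U_x$. Hence (3) holds with $\Delta=O(\Delta_0)$.
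\end{proof}

We now introduce colors $1,\ldots,C$, where $D/2\leq C\leq2D$. The elements of
$$\Omega=\B\cup(\{1,\ldots,C\}\times\PP)$$
are called {\em vertices}. Giving color $c$ to a block $T$ is recorded by the {\em tile} $t(c,T)=\{T\}\cup\{(c,p):p\in T\}$, a set of $\theta+1$ vertices. A subset of $\Omega$ is {\em tileable} if it is a disjoint union of tiles. For $L\in\Z^{\Omega}$, let $L_*\in\Z^{\B}$ be its restriction to $\B$, and define $L_c\in\Z^{\PP}$ by $L_c(p)=L(c,p)$.

\begin{Definition}
A vector $L\in\Z^{\Omega}$ is {\em admissible} if $L_c\in\Lambda$ for every $c$ and $\sum_cL_c=\partial L_*$. The {\em load} of a multiset $L$ of vertices is $(\partial L_*+\sum_cL_c)(p)$ at a point $p$, and $\|L_c\|$ at a color $c$. The multiset is {\em $\alpha$-sparse} if its load is at most $\alpha D$ at every point and at most $\alpha v$ at every color. A list of vertex sets is $\alpha$-sparse if their sum is.
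\end{Definition}

The admissible vectors form a group that contains every tile.

\begin{Lemma}\label{lem:signed}
Let $\alpha\ll\beta$ and let $X\subseteq\Omega$ be $\alpha$-sparse. There is a $\beta$-sparse list $\Q$ of tiles such that every admissible set $L\subseteq X$ can be written as $\sum_{e\in\Q}\varepsilon_e e$ with all $\varepsilon_e\in\{0,1,-1\}$.
\end{Lemma}

\begin{proof}
Choose $\alpha\ll\rho_1\ll\rho_2\ll\beta$. We shall find nonnegative vectors $w_c\in\R^{\B}$ with $\|w_c\|=O(\rho_2v)$ and $\sum_c\partial w_c=O(\rho_2D)$ such that, for every admissible $L\subseteq X$, there are $y_c\in\Z^{\B}$ satisfying
\begin{equation}\label{eq:signed}
|y_c|\leq w_c,\qquad\partial y_c=L_c,\qquad\sum_cy_c=L_*.
\end{equation}
Then $L=\sum_{c,T}y_c(T)t(c,T)$, so we may let $\Q$ contain $\lfloor w_c(T)\rfloor$ copies of $t(c,T)$.

Step 1. We treat each color separately. Apply Lemma~\ref{lem:inverse} with $\rho_1$, and transport the result by independent uniformly random elements of $\gl(V)$, one for each color. This gives $\sigma_c$, $a_{c,p}$ and $b_c$ with the properties in that lemma. Put $u_c=b_c+\sum_{p\in X_c}|a_{c,p}|$. Then $|\sigma_c(L_c)|\leq u_c$ and $\|u_c\|=O(\rho_1v)$.

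Fix a point $x$. The mean of $(\partial b_c)(x)$ is $O(\rho_1)$. The distribution of $a_{c,p}$ is invariant under the stabilizer of $p$, so the mean of $(\partial|a_{c,p}|)(x)$ is $O(1/v)$ if $x\neq p$, and $O(1)$ if $x=p$. Since $X$ is $\alpha$-sparse, $\sum_c(\partial u_c)(x)$ has mean $O(\rho_1D)$. Its terms are independent, and are bounded by a constant by Lemma~\ref{lem:inverse}(3). By Hoeffding's inequality we can fix the choices so that $\sum_c\partial u_c=O(\rho_1D)$.

Step 2. We correct the block coordinates. For admissible $L\subseteq X$, the vector $r=L_*-\sum_c\sigma_c(L_c)$ satisfies $\partial r=0$ and $|r|\leq u$, where $u=\lfloor X_*+\sum_cu_c\rfloor$. We have $\partial u=O(\rho_1D)$, and so $\|u\|=O(\rho_1Dv)$. Write $u=u'_1+\cdots+u'_J$ with nonnegative integer vectors such that $\|u'_j\|\leq\rho_2v$ and $J=O(\rho_1D/\rho_2)\leq C$. This decomposition does not depend on $L$.

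Let $\sigma,a_p,b,\Delta$ be given by Lemma~\ref{lem:inverse} with $\rho_2$. Write $r=r_1+\cdots+r_J$ with integer vectors $|r_j|\leq u'_j$, and put
$$z_j=\partial(r_1+\cdots+r_j),\qquad y'_j=r_j-\sigma(z_j)+\sigma(z_{j-1}).$$
Then $\partial y'_j=0$. Also $\sum_jy'_j=r$, because $z_0=z_J=0$. By Lemma~\ref{lem:inverse}(1),
$$|y'_j|\leq w'_j:=u'_j+\sum_p(\partial u'_j)(p)|a_p|+2b.$$
Parts (2) and (3) of that lemma give $\|w'_j\|=O(\rho_2v)$ and
$$\sum_j\partial w'_j\leq(1+\Delta)\max_p(\partial u)(p)+2J\Delta\leq\rho_2D.$$
Set $y'_c=w'_c=0$ for $c>J$. Then $y_c=\sigma_c(L_c)+y'_c$ and $w_c=u_c+w'_c$ satisfy \eqref{eq:signed}.
\end{proof}

It remains to turn signed sums into tilings. A grid with rows $R_i$ and columns $R'_i$, together with two distinct colors $c$ and $c'$, gives an {\em exchange}. This is a vertex set with the two tilings
$$\{t(c,R_i),t(c',R'_i):1\leq i\leq\theta\}\qquad\text{and}\qquad\{t(c',R_i),t(c,R'_i):1\leq i\leq\theta\}.$$
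Tiles from opposite tilings share at most one vertex. We use three kinds of {\em requests}, each with a {\em root} and a set of {\em solutions}.
\begin{enumerate}
\item[(a)] The root is a vertex, and a solution is a tile containing it.
\item[(b)] The root is a tile, and a solution is an exchange that uses this tile.
\item[(c)] The root is a pair of tiles with exactly one common vertex, and a solution is an exchange that has them in opposite tilings.
\end{enumerate}
In (c), the tiles are either $t(c,T)$ and $t(c',T)$, or $t(c,T)$ and $t(c,T')$ with $|T\cap T'|=1$. So a random solution of any request is obtained by choosing, uniformly and independently, an extension and a color, where these are not already given. The vertices, points and colors occurring in the root are called old, and the others occurring in the solution are called new.

Consider a random solution. A fixed color is new with probability $O(1/D)$. A fixed vertex $(c,p)$ is not new if $c$ and $p$ are both old. By Lemma~\ref{lem:ext}, it is new with probability $O(1/v)$ if only $c$ is old, $O(1/D)$ if only $p$ is old, and $O(1/(Dv))$ if neither is old. Summing these bounds and those of Lemma~\ref{lem:ext}(2), we find that for every $\beta$-sparse set $Y$,
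\begin{equation}\label{eq:avoid}
\Pr(\text{some new vertex lies in }Y)=O(\beta).
\end{equation}

\begin{Lemma}\label{lem:greedy}
Let $\alpha\ll\beta,\gamma$ and let $F\subseteq\Omega$ be $\alpha$-sparse. Suppose that the roots of a list of requests form an $\alpha$-sparse list, and that for each request a proportion at least $\gamma$ of its solutions are permitted. Then permitted solutions can be chosen so that their sets of new vertices are pairwise disjoint, avoid $F$, and have a $\beta$-sparse union.
\end{Lemma}

\begin{proof}
Treat the requests in turn, and let $Y$ be the set of new vertices chosen so far. Call a point full if $Y$ has load at least $\sqrt\alpha D$ at it, and call a color full if $Y$ has load at least $\sqrt\alpha v$ at it. We choose a permitted solution with no new vertex in $F\cup Y$ and no full new point or color.

There are at most $\alpha Dv$ requests, so at any time $O(\sqrt\alpha v)$ points and $O(\sqrt\alpha D)$ colors are full. The load at a full point grows only through requests in which that point is old, and there are at most $\alpha D$ of these. The same holds for colors with $\alpha v$ in place of $\alpha D$. Hence $Y$ is always $2\sqrt\alpha$-sparse. By \eqref{eq:avoid} and Lemma~\ref{lem:ext}, our restrictions exclude a proportion $O(\sqrt\alpha)<\gamma$ of the solutions, so the process never stops early.
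\end{proof}

In the rest of this section we apply Lemma~\ref{lem:greedy} in a bounded number of rounds. All solutions are permitted, and before each round $F$ is enlarged to contain every vertex that has occurred so far. We call the resulting solutions {\em fresh}. The roots in each round come from the input list or from earlier solutions, each of which is used $O(1)$ times. Thus a chain of constants $\alpha\ll\alpha_1\ll\alpha_2\ll\cdots\ll\beta$ shows that every round can be carried out and that the union of everything constructed is $\beta$-sparse.

\begin{Lemma}\label{lem:local}
Let $\alpha\ll\beta$ and let $F\subseteq\Omega$ be $\alpha$-sparse. Let $W_1,\ldots,W_m\subseteq\Omega$ each be written as a signed sum of at most $\theta+2$ tiles, and suppose that the list of all these terms is $\alpha$-sparse. Then there are pairwise disjoint sets $B_1,\ldots,B_m$, disjoint from $F\cup\bigcup_iW_i$ and with $\beta$-sparse union, such that $B_i$ and $B_i\cup W_i$ are both tileable for every $i$.
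\end{Lemma}

\begin{proof}
For each term $e$ choose a fresh exchange using $e$, and let $Y_e$ be its set of new vertices. For $y\in e$, let $f_{e,y}$ be the tile through $y$ in the tiling opposite to $e$, and put $S_{e,y}=f_{e,y}\setminus\{y\}$. The sets $S_{e,y}$ are disjoint subsets of $Y_e$. The two tilings show that both $Y_e$ and $Y'_e=Y_e\setminus\bigcup_{y\in e}S_{e,y}$ are tileable.

Fix $i$ and a vertex $y$. In the expression for $W_i$, pair each negative term $e'$ containing $y$ with its own positive term $e$ containing $y$. One positive term is left over if $y\in W_i$, and none otherwise. For each pair, $f_{e,y}$ and $f_{e',y}$ share only $y$, so we can choose a fresh exchange having them in opposite tilings. If $Z$ is its set of new vertices, then $Z\cup S_{e,y}$ and $Z\cup S_{e',y}$ are both tileable, since each is the exchange with one tile removed. Let $B_i$ be the union of all sets $Y_e$ and $Z$ that belong to $W_i$.

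To tile $B_i$, use $Y_e$ for each positive term, $Y'_{e'}$ for each negative term, and $Z\cup S_{e',y}$ for each pair. To tile $B_i\cup W_i$, use $Y_{e'}$ for each negative term, $Y'_e$ for each positive term, $Z\cup S_{e,y}$ for each pair, and the tile $f_{e,y}$ for the term $e$ left over at each $y\in W_i$.
\end{proof}

\begin{Lemma}[{\cite[Lemma 10.7]{mon}}]\label{lem:robust}
For every $m\geq1$ there is a bipartite graph with classes $I\cup I_0$ and $K$, where $|I|=2m$, $|I_0|\leq2m$ and $|K|=|I_0|+m$, whose maximum degree is at most an absolute constant, and in which $I'\cup I_0$ has a perfect matching to $K$ for every $m$-subset $I'$ of $I$.
\end{Lemma}

Montgomery proves this for large $m$ with $|I_0|=2m$. For bounded $m$, take a complete bipartite graph with $I_0=\emptyset$.

\begin{Theorem}\label{thm:absorber}
Let $\alpha\ll\beta$ and $X\subseteq F\subseteq\Omega$, where $F$ is $\alpha$-sparse. There is a $\beta$-sparse set $A\subseteq\Omega\setminus F$ such that $A\cup L$ is tileable for every admissible set $L\subseteq X$.
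\end{Theorem}

\begin{proof}
Choose $\alpha\ll\alpha'\ll\beta$, and let $\Q$ be an $\alpha'$-sparse list given by Lemma~\ref{lem:signed}. Let $\Q^*$ contain two copies of each member of $\Q$, and let $2m_x$ be the number of members of $\Q^*$ containing the vertex $x$. For an admissible set $L\subseteq X$, take $1+\varepsilon_e$ copies of each $e\in\Q$. This gives a sublist $\Q_L$ of $\Q^*$ that covers each vertex $x$ exactly $m_x+L(x)$ times.

A {\em socket at $x$} is a set $S=f\setminus\{x\}$, where $f$ is a fresh tile through $x$. To make a {\em plug at $x$}, choose a fresh tile $f$ through $x$, and then a fresh tile $f_y$ through each $y\in f\setminus\{x\}$. The plug is $Z=\bigcup_y(f_y\setminus\{y\})$, and as a vector it equals $\{x\}-f+\sum_yf_y$. Consequently the union of a socket and a plug at the same vertex is a signed sum of $\theta+2$ tiles.

For every $e\in\Q^*$ and $x\in e$ choose a socket $S_{e,x}$ at $x$. For every $x$ with $m_x>0$ take the graph of Lemma~\ref{lem:robust} with $m=m_x$. Identify $I$ with the sockets $S_{e,x}$, $I_0$ with further sockets at $x$, and $K$ with plugs at $x$. Let $A_0$ be the union of all sockets and plugs. Let $\mathcal W$ consist of the sets $S\cup Z$ for the edges $SZ$ of these graphs, together with the sets
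$$W_e=\bigcup_{x\in e}S_{e,x}=\sum_{x\in e}(S_{e,x}\cup\{x\})-e\qquad(e\in\Q^*).$$
Since the graphs have bounded degree, each chosen tile occurs in $O(1)$ of the signed sums. So Lemma~\ref{lem:local} gives sets $B_W$ for $W\in\mathcal W$ that avoid $F\cup A_0$. Put $A=A_0\cup\bigcup_WB_W$.

Let $L\subseteq X$ be admissible. Select $W_e$ for every $e\in\Q^*\setminus\Q_L$. At each vertex $x$ this leaves $m_x+L(x)$ of the sockets $S_{e,x}$. If $x\in L$, join one of them to $x$ to form a tile. Match the remaining $m_x$ sockets and those of $I_0$ to the plugs at $x$, and select the corresponding sets $S\cup Z$. We have now partitioned $A_0\cup L$ into tiles and selected members of $\mathcal W$. Tile $B_W\cup W$ when $W$ is selected, and tile $B_W$ otherwise.
\end{proof}

\section{The chromatic index of $\pg(n,q)$}\label{sec:3}

We use the following form of the nibble. It is the theorem of Ehard, Glock and Joos \cite[Theorem 1.2]{egj} applied to the weight functions $e\mapsto|e\cap U|$.

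\begin{Lemma}\label{lem:nibble}
Fix $r\geq2$ and $\xi\in(0,1)$, and let $\Delta\to\infty$. Let $\mathcal H$ be an $r$-uniform hypergraph in which every vertex has degree $(1+o(1))\Delta$ and any two vertices lie in at most $\Delta^{1-\xi}$ edges. Let $\mathcal U$ be a family of vertex sets, each of size at least $\Delta^\xi$. If $|\mathcal U|$ and the number of vertices are bounded by a polynomial in $\Delta$, then some matching of $\mathcal H$ covers all but $o(|U|)$ vertices of every $U\in\mathcal U$.
\end{Lemma}

\begin{Lemma}\label{lem:approx}
Let $\beta\ll1$. Suppose that $Y\subseteq\Omega$ has a $\beta$-sparse complement and that $\sum_cY_c-\partial Y_*=o(D)$. Then $Y$ has a tileable subset whose complement in $Y$ is $o(1)$-sparse.
\end{Lemma}

\begin{proof}
The hypotheses imply $C=(1+O(\beta))D$. By \eqref{eq:avoid}, every vertex of $Y$ lies in $(1+O(\beta))D$ tiles contained in $Y$. We assign weights to these tiles so that every vertex of $Y$ has weighted degree $1+o(1)$.

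For each block $T\in Y$, share a total weight of $1$ equally among the tiles $t(c,T)\subseteq Y$. A vertex $(c,p)\in Y$ then has weighted degree $1-z(c,p)$ with $z(c,p)=O(\beta)$. Let $\Gamma_p=\{c:(c,p)\in Y\}$. We have $\sum_{c\in\Gamma_p}z(c,p)=|\Gamma_p|-(\partial Y_*)(p)=o(D)$. So the average $\bar z_p$ of $z(c,p)$ over $c\in\Gamma_p$ is $o(1)$.

For distinct $c,c'\in\Gamma_p$, let $\mathcal U(p,c,c')$ be the set of $(k+1)$-dimensional subspaces $U$ through $p$ such that $t(c,T)$ and $t(c',T)$ lie in $Y$ for all blocks $T\subset U$. A random $(k+1)$-dimensional subspace through $p$ contains another fixed point with probability $O(1/v)$, a fixed block through $p$ with probability $O(1/D)$, and any other fixed block with probability $O(1/N)$. Therefore
$$|\mathcal U(p,c,c')|=(1-O(\beta))\gaussm{n}{k}=\Theta(Dv).$$

For $U\in\mathcal U(p,c,c')$, consider the operation that adds $\delta_{p,U}(T)/M$ to the weight of $t(c,T)$ and subtracts it from the weight of $t(c',T)$, for all $T\subset U$. By \eqref{eq:decoder}, it raises the degree of $(c,p)$ by $1$, lowers that of $(c',p)$ by $1$, and changes no other degree. For every $p$, every ordered pair $(c,c')$ and every such $U$, apply this operation with coefficient
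$$\frac{z(c,p)}{|\Gamma_p|\,|\mathcal U(p,c,c')|}=O\Big(\frac{\beta}{D^2v}\Big).$$
The degree of $(c,p)$ changes by $z(c,p)-\bar z_p$, so it becomes $1-\bar z_p=1+o(1)$. A block lies in $O(v)$ subspaces $U$, so a tile takes part in $O(Dv)$ operations. Hence all weights are still $(1+O(\beta))/D$, and in particular lie between $0$ and $2/D$.

Keep each tile independently with probability $D/2$ times its weight. By Hoeffding's inequality we obtain a hypergraph on $Y$ with all degrees $(1+o(1))D/2$. Two vertices lie in $O(D/v)$ common tiles. Now apply Lemma~\ref{lem:nibble} to the sets of vertices of $Y$ that involve a given point or a given color.
\end{proof}

We can now prescribe the points covered by each color class.

\begin{Theorem}\label{thm:holes}
For any $q$ and $d$ there is $\varepsilon>0$ such that the following holds for all sufficiently large $n$. Let $\G\subseteq\B$ contain at least $(1-\varepsilon)D$ blocks through every point. Let $P_1,\ldots,P_C$ be sets of at least $(1-\varepsilon)v$ points, where $C\leq(1+\varepsilon)D$. Then $\G$ can be partitioned into partial $d$-spreads $\G_1,\ldots,\G_C$, with $\G_c$ covering exactly $P_c$, if and only if
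\begin{enumerate}
\item[$(1)$] $P_c\in\Lambda$ for every $c$, and
\item[$(2)$] $\sum_cP_c=\partial\G$.
\end{enumerate}
\end{Theorem}

\begin{proof}
Necessity is clear. For sufficiency, choose $\varepsilon\ll\beta\ll1$ and put $R=\G\cup\bigcup_c(\{c\}\times P_c)$. By (2), $C\geq(1-\varepsilon)D$. The set $R$ is admissible and $\Omega\setminus R$ is $3\varepsilon$-sparse. A tiling of $R$ gives the required partition, with $T\in\G_c$ when the tile $t(c,T)$ is used.

Step 1. We set aside a reserve. Let $X$ contain each vertex of $R$ independently with probability $\varepsilon$. By Hoeffding's inequality and (2), with high probability $X$ is $3\varepsilon$-sparse and $\sum_cX_c-\partial X_*=o(D)$.

For $x\in R$, consider the proportion of tiles through $x$ whose other vertices all lie in $X$. By \eqref{eq:avoid}, its mean is at least $\varepsilon^\theta/2$. It depends on $O(D)$ vertices that each affect it by $O(1/D)$, and on at most $v$ vertices that each affect it by $O(1/v)$. By McDiarmid's inequality we can fix $X$ with the properties above so that, in addition, all these proportions are at least $\varepsilon^\theta/4$.

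Step 2. We choose an absorber. Apply Theorem~\ref{thm:absorber} with $F=X\cup(\Omega\setminus R)$ to get a $\beta$-sparse set $A\subseteq R\setminus X$. Taking $L=\emptyset$ shows that $A$ is tileable, and hence admissible.

Step 3. We cover $Y=R\setminus(A\cup X)$. By Lemma~\ref{lem:approx}, applied with $2\beta$, disjoint tiles inside $Y$ cover all but an $o(1)$-sparse subset of $Y$. Regard each uncovered vertex as the root of a request of kind (a), and permit the tiles whose other vertices lie in $X$. By Step 1 and Lemma~\ref{lem:greedy}, these vertices can be covered by disjoint permitted tiles.

Let $L$ be the part of $X$ that is still uncovered. It is obtained from $R$ by subtracting $A$ and some tiles, so it is admissible. Therefore $A\cup L$ is tileable, and this completes a tiling of $R$.
\end{proof}

For the next two lemmas assume that $k$ does not divide $n+1$. Put
$$\mu=\mu_d(n,q),\qquad C=\lceil N/\mu\rceil,\qquad s=C\mu-N.$$
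Let $H$ be the set of holes of a largest partial $d$-spread, and let $h=|H|=v-\theta\mu>0$. By \eqref{eq:beu}, $h\leq q^{2k}$. Since $N/\mu=Dv/(v-h)$, we have $D<C=(1+o(1))D$. The number $s<\mu$ is the total room left in $C$ color classes, and we first show that it is never small.

\begin{Lemma}\label{lem:slack}
Let $G=|\gl_k(q)|$. Then $s\geq\mu/(2G)$.
\end{Lemma}

\begin{proof}
Choose a hyperplane that misses some point of $H$. There are $q^n$ points off this hyperplane, and each block contains either $0$ or $q^{k-1}$ of them. So the number of holes off the hyperplane is a positive multiple of $q^{k-1}$, and $h\geq q^{k-1}$.

Put $\Phi(x)=\prod_{i=0}^{k-1}(x-q^i)$ and $x_0=1+(q-1)h$. Then $x_0>q^{k-1}$, so $0<\Phi(x_0)=O(1)$. Moreover,
$$GN=\Phi(q^{n+1})\qquad\text{and}\qquad q^{n+1}-x_0=(q^k-1)\mu.$$
Hence $GN\equiv\Phi(x_0)\pmod\mu$, that is, $Gs\equiv-\Phi(x_0)\pmod\mu$. As $s\geq0$, it follows that $Gs\geq\mu-\Phi(x_0)\geq\mu/2$.
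\end{proof}

\begin{Lemma}\label{lem:design}
For every constant $\varepsilon>0$ there are sets $P_1,\ldots,P_C\in\Lambda$, each of at least $(1-\varepsilon)v$ points, such that every point lies in exactly $D$ of them.
\end{Lemma}

\begin{proof}
By a {\em copy} of $H$ we mean an image of $H$ under $\gl(V)$. The complement of any copy is a disjoint union of blocks. Put $\lambda=C-D$, so that
\begin{equation}\label{eq:count}
\lambda v=Ch+\theta s.
\end{equation}
Write $C=av+m$ with integers $a\geq0$ and $0\leq m<v$, and put $\ell=\lambda-ah$. Then $\ell v=mh+\theta s$ and $0<\theta s<v$, so $1\leq\ell\leq h$. Write $m=m_1+\cdots+m_\ell$ with nonnegative parts that differ by at most one. By Lemma~\ref{lem:slack}, there is $\kappa>0$, depending only on $q$ and $d$, such that $m_ih\leq(1-\kappa)v$ for every $i$. Choose $\tau\ll\eta\ll\kappa,\varepsilon$.

\begin{Claim}\label{claim:layers}
There are pairwise disjoint sets $X_1,\ldots,X_\ell$ of at most $2\eta v$ points such that, for each $i$, $\PP$ can be partitioned into $m_i$ copies of $H$, some blocks, and a subset of $X_i$.
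\end{Claim}

\begin{proof}
Independently for each point, put it in at most one of the sets $X_i$, with probability $\eta$ for each. For each $i$, split the points outside $X_i$ independently between two sets $Y_i$ and $Z_i$, so that a point belongs to $Y_i$ with overall probability $\pi_i=m_ih/v+\tau$. It then belongs to $Z_i$ with probability at least $\kappa/2$.

Since $\gl(V)$ is $2$-transitive on points, each point lies in the same number $\Delta$ of copies of $H$, and two points lie in $\Delta(h-1)/(v-1)$ copies. As $h\geq2$, we have $(v-1)/(h-1)\leq\Delta\leq v^h$. By McDiarmid's inequality we may assume the following for every $i$.
\begin{itemize}
\item The sizes of $X_i$, $Y_i$ and $Z_i$ are within $o(v)$ of their means.
\item Each point of $Y_i$ lies in $(1+o(1))\pi_i^{h-1}\Delta$ copies of $H$ inside $Y_i$.
\item Each point of $Z_i$ lies on $(1+o(1))(1-\eta-\pi_i)^{\theta-1}D$ blocks inside $Z_i$.
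\item Each point lies on at least $\eta^\theta D$ blocks whose other points are in $X_i$.
\end{itemize}
By Lemma~\ref{lem:nibble}, disjoint copies of $H$ inside $Y_i$ cover all but $o(v)$ of its points. There are at least $m_i$ of them, and we keep exactly $m_i$. Likewise, disjoint blocks inside $Z_i$ cover all but $o(v)$ of its points. At most $2\tau v$ points outside $X_i$ remain uncovered. Cover them one at a time by blocks whose other points are unused points of $X_i$. This is possible because the used points of $X_i$ exclude only $O(\tau D)<\eta^\theta D$ blocks at each step.
\end{proof}

The $v$ images of $H$ under a Singer cycle, counted with multiplicity, cover every point $h$ times. Take them $a$ times, and add the $\ell$ partitions of Claim~\ref{claim:layers}. We obtain copies $H_1,\ldots,H_C$ of $H$, a list $\mathcal T$ of blocks and a vector $E$ with
\begin{equation}\label{eq:design}
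\sum_{c=1}^CH_c+\sum_{T\in\mathcal T}T+E=\lambda\PP.
\end{equation}
Since the sets $X_i$ are disjoint, $E$ is a set, and $|E|\leq2h\eta v$. It lies in $\Lambda$, because $\partial\B=D\PP$ and so
$$E=\sum_c(\PP-H_c)-\partial\B-\sum_{T\in\mathcal T}T.$$

We now merge $E$ and the members of $\mathcal T$ into the sets $H_c$. By \eqref{eq:count}, $\lambda=O(D/v)$. Comparing \eqref{eq:count} with \eqref{eq:design} gives $|\mathcal T|\leq s<v/\theta\leq D$. At most $\lambda|E|=O(\eta D)<C$ of the sets $H_c$ meet $E$, so we can add $E$ to one that does not. Then add each $T\in\mathcal T$ in turn to a current set that is disjoint from $T$ and has so far received at most one block. At each step at most $\theta\lambda+D/2<C$ sets are unavailable.

The resulting sets $H'_c$ have at most $h+2\theta+2h\eta v\leq\varepsilon v$ points, and they cover every point exactly $\lambda$ times. Each differs from $H_c$ by an element of $\Lambda$. Hence the sets $P_c=\PP\setminus H'_c$ lie in $\Lambda$ and cover every point $C-\lambda=D$ times.
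\end{proof}

\begin{proof}[{\bf Proof of Theorem~\ref{thm:main}}]
Apply Theorem~\ref{thm:holes} with $\G=\B$. If $k$ divides $n+1$, then a $d$-spread exists, so $\PP\in\Lambda$ and $N/\mu_d(n,q)=D$. In this case take $C=D$ and $P_c=\PP$ for every $c$. Otherwise take $C=\lceil N/\mu_d(n,q)\rceil=(1+o(1))D$ and the sets $P_c$ of Lemma~\ref{lem:design}. In both cases $\B$ is partitioned into $\lceil N/\mu_d(n,q)\rceil$ partial $d$-spreads. Lemma~\ref{lem:lower} gives the reverse inequality.
\end{proof}

\section{Concluding remarks}

In large dimension, Theorem~\ref{thm:main} turns every determination of $\mu_d(n,q)$ into a determination of the chromatic index. For example, let $x=2^{n+1}$, and let $x_0=1$, $9$ or $18$ according as $n+1\equiv0$, $1$ or $2\pmod 3$. It is shown in \cite{ez} that $\mu_2(n,2)=(x-x_0)/7$ for $n\geq5$. So for all large $n$,
$$\chi'_2(\pg(n,2))=\left\lceil\frac{(x-1)(x-2)(x-4)}{24(x-x_0)}\right\rceil.$$

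Theorem~\ref{thm:holes} also gives a completion result. Suppose that $n$ is large and $d+1$ divides $n+1$. Then any $m\leq\varepsilon D$ $d$-spreads, no two of which share a block, extend to a $d$-parallelism. To see this, let $\G$ consist of the unused blocks and take $P_1=\cdots=P_{D-m}=\PP$.

Our threshold $n_0(q,d)$ depends on $q$, and we have not estimated it. The argument therefore proves the conjecture of Xu and Feng only for large $n$, and it says nothing about the lines of $\pg(4,q)$ or about $d$-parallelisms of $\pg(2d+1,q)$. It would be interesting to know whether the bound of Lemma~\ref{lem:lower} is attained in these smallest dimensions as well.

\begin{thebibliography}{99}

\bibitem{b76} R.D. Baker, Partitioning the planes of $AG_{2m}(2)$ into $2$-designs, Discrete Math., 15 (1976), 205--211.

\bibitem{bar} Zs. Baranyai, On the factorization of the complete uniform hypergraph, in: Infinite and Finite Sets, Vol. I, North-Holland, Amsterdam, 1975, 91--108.

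\bibitem{b74} A. Beutelspacher, On parallelisms in finite projective spaces, Geom. Dedicata, 3 (1974), 35--40.

\bibitem{b75} A. Beutelspacher, Partial spreads in finite projective spaces and partial designs, Math. Z., 145 (1975), 211--229.

\bibitem{dp} M. Delcourt and L. Postle, Refined absorption: a new proof of the existence conjecture, arXiv:2402.17855.

\bibitem{d72} R.H.F. Denniston, Some packings of projective spaces, Atti Accad. Naz. Lincei Rend., 52 (1972), 36--40.

\bibitem{egj} S. Ehard, S. Glock and F. Joos, Pseudorandom hypergraph matchings, Combin. Probab. Comput., 29 (2020), 868--885.

\bibitem{ez} S. El-Zanati, H. Jordon, G. Seelinger, P. Sissokho and L. Spence, The maximum size of a partial $3$-spread in a finite vector space over GF$(2)$, Des. Codes Cryptogr., 54 (2010), 101--107.

\bibitem{etz} T. Etzion, Problems on $q$-analogs in coding theory, arXiv:1305.6126.

\bibitem{etz15} T. Etzion, Partial $k$-parallelisms in finite projective spaces, arXiv:1302.3629.

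\bibitem{gklo} S. Glock, D. K\"uhn, A. Lo and D. Osthus, The existence of designs via iterative absorption: hypergraph $F$-designs for arbitrary $F$, Mem. Amer. Math. Soc., 284 (2023).

\bibitem{kee} P. Keevash, A short proof of the existence of designs, arXiv:2411.18291.

\bibitem{kss} P. Keevash, A. Sah and M. Sawhney, The existence of subspace designs, arXiv:2212.00870.

\bibitem{m13} M. Meszka, The chromatic index of projective triple systems, J. Combin. Des., 21 (2013), 531--540.

\bibitem{mon} R. Montgomery, Spanning trees in random graphs, Adv. Math., 356 (2019), 106793.

\bibitem{ns} E.L. N\u astase and P.A. Sissokho, The maximum size of a partial spread in a finite projective space, J. Combin. Theory Ser. A, 152 (2017), 353--362.

\bibitem{ps} N. Pippenger and J. Spencer, Asymptotic behavior of the chromatic index for hypergraphs, J. Combin. Theory Ser. A, 51 (1989), 24--42.

\bibitem{sar} J.F. Sarmiento, On point-cyclic resolutions of the $2$-$(63,7,15)$ design associated with $\pg(5,2)$, Graphs Combin., 18 (2002), 621--632.

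\bibitem{xf} L. Xu and T. Feng, The chromatic index of finite projective spaces, arXiv:2206.00900.

\bibitem{zz} T. Zhang and Y. Zhou, New lower bounds for partial $k$-parallelisms, J. Combin. Des., 28 (2020), 75--84.

\end{thebibliography}

\end{document}
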